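\documentclass[a4paper,12pt]{elsarticle}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newdefinition{rem}[thm]{Remark}

\newcommand\A{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\Q{\mathbb{Q}}
\newcommand\Z{\mathbb{Z}}
\newcommand\OO{\mathcal{O}}
\newcommand\perf{\mathrm{perf}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\dv{\operatorname{div}}

\begin{document}
\begin{frontmatter}
\title{On generic $\mathbb A^2$-fibrations and acyclic plane curves in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over an algebraically closed field of positive characteristic, we prove that if the generic fibre of a polynomial in three variables is an affine plane, then all its fibres are affine planes and it becomes a variable after adjoining one indeterminate. It is also a variable up to a purely inseparable extension. We further prove that the theorems of Lin--Zaidenberg and of Jung--van der Kulk hold in positive characteristic once partial Frobenius maps are allowed.
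\end{abstract}
\end{frontmatter}

\section{Introduction}

We fix an algebraically closed field $k$ of characteristic $p>0$ and a prime $\ell\ne p$. We write $A=R^{[n]}$ when $A$ is a polynomial algebra in $n$ variables over a ring $R$. An \textit{$\A^n$-fibration} over $R$ is a flat $R$-algebra of finite type whose fibres are polynomial rings in $n$ variables over the respective residue fields.

\medskip

The perfect closure of a $k$-domain $B$ is $B_\perf=\bigcup_e B^{1/p^e}$. An extension $A\subseteq B$ is \textit{purely inseparable} if $A_\perf=B_\perf$. An element $f$ of $B=k^{[n]}$ is a \textit{variable} if $B=k[f]^{[n-1]}$. We call it a \textit{$p$-variable} if $B$ is purely inseparable over $k[f,g_2,\dots,g_n]$ for some $g_i\in B$. A \textit{line} is an element $f\in k[x,y]$ with $k[x,y]/(f)=k^{[1]}$.

\bigskip

In relative dimension one, the generic fibre largely determines the other fibres. The following is a special case of (\cite{Dut95}, 3.4); see also \cite{RS79}.

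\begin{thm}\label{Dutta}
Let $R$ be a PID with fraction field $K$ and $A$ a faithfully flat $R$-algebra of finite type. If $A\otimes_RK=K^{[1]}$ and the closed fibres are geometrically integral, then $A=R^{[1]}$.
\end{thm}

Das and Dutta \cite{DD} showed that, in results of this kind, finite generation can be traded for a retraction with finitely generated kernel. Theorem \ref{Dutta} implies, in every characteristic, that a polynomial in two variables with generic fibre $\A^1$ is a variable. In relative dimension two the corresponding statement is a theorem of Kaliman (\cite{Kal02}; see also \cite{DK09}).

\begin{thm}\label{Kaliman}
Let $k_0$ be a field of characteristic zero and $F\in B=k_0^{[3]}$. If $B\otimes_{k_0[F]}k_0(F)=k_0(F)^{[2]}$, then $B=k_0[F]^{[2]}$.
\end{thm}

The difficult part is to show that the special fibres are planes. After that one can apply Sathaye's theorem \cite{Sat83} that $\A^2$-fibrations over a discrete valuation ring containing $\Q$ are trivial. In positive characteristic Sathaye's theorem fails \cite{Asa87}, and to our knowledge it was not known whether the special fibres of such an $F$ are even smooth. Our first result is the following (see Theorem \ref{ThA}).

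\bigskip

\noindent{\bf Theorem A.} {\it Let $F\in B=k^{[3]}$ be such that $B\otimes_{k[F]}k(F)=k(F)^{[2]}$. Then:
\begin{enumerate}
\item[\rm(I)] $B/(F-c)B=k^{[2]}$ for every $c\in k$.
\item[\rm(II)] $B^{[1]}=k[F]^{[3]}$.
\item[\rm(III)] $F$ is a $p$-variable of $B$.
\end{enumerate}}

We do not prove that $F$ is a variable of $B$ itself. That question is reduced to one explicit family of threefolds (Remark \ref{last}). The method also shows that \emph{every} non-trivial $\A^2$-fibration over the affine line gives, after a ramified base change, a counterexample to the cancellation problem (Corollary \ref{cancel}). This extends Gupta's theorem \cite{Gup14a} on the examples of Asanuma.

\medskip

Behind Theorem \ref{Kaliman} lies the classification of acyclic plane curves. It is due to Abhyankar--Moh \cite{AM75} and Suzuki \cite{Suz74} for smooth curves, and to Lin and Zaidenberg \cite{ZL83} in general.

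\begin{thm}\label{LZ}
If an irreducible curve in $\mathbb C^2$ is homeomorphic to $\mathbb C$, then in suitable coordinates its equation is $x=0$ or $x^a=y^b$ with $a,b$ coprime.
\end{thm}

This too fails in characteristic $p$. There are lines which are not variables, and the injective curves $s\mapsto(s^p,P(s))$ can have any number of singular points. We prove that Frobenius accounts for every such failure (see Theorem \ref{ThB}).

\bigskip

\noindent{\bf Theorem B.} {\it Let $f\in B=k^{[2]}$ be irreducible. Suppose that the curve $C=V(f)$ has normalisation $\A^1$ and that $\A^1\to C$ is bijective. Then there exist $X,Y$ with $B_\perf=k[X,Y]_\perf$ such that one of the following holds:
\begin{enumerate}
\item[\rm(i)] $f=X$.
\item[\rm(ii)] $C$ is singular and $f=X^a-Y^b$, where $a,b\ge2$ are prime to each other and to $p$.
\end{enumerate}}

Only the smooth case, which is discussed as a conjecture in \cite{Gan85} and \cite{Dai15}, enters into Theorem A. The pairs $(X,Y)$ which can occur are described by the next result (see Proposition \ref{PropA}). It makes Theorem B a constructive classification of the injective morphisms $\A^1\to\A^2$.

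\bigskip

\noindent{\bf Proposition A.} {\it The group of $k$-automorphisms of $k[x,y]_\perf$ is generated by the automorphisms of $k[x,y]$ and the map $(x,y)\mapsto(x,y^p)$.}

\bigskip

In fact we factor every purely inseparable extension of polynomial rings in two variables. Extensions of degree $p$ were described by Ganong \cite{Gan82}, and those of higher degree were studied by Daigle \cite{Dai94}.

\section{A version of the Jung--van der Kulk theorem for purely inseparable extensions}

We begin with an estimate for derivations which lower a degree function.

\begin{lem}\label{RR}
Let $-\deg$ be a divisorial valuation of $k(x,y)$ over $k$ such that $\deg\ge0$ on $k[x,y]\setminus\{0\}$ and $0<\deg x<\deg y$. Let $D=P\partial_x+Q\partial_y$, where $P,Q\in k[x,y]$ are coprime, and let $d$ be the larger of their total degrees. Suppose that $\deg Dh<\deg h$ for all $h\in k(x,y)^*$. Put
\[W=y^{d-1}k[x/y,1/y],\qquad W^-=\{h\in W:\deg h<0\}.\]
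Then $\dim_kW/W^-\le d(d+1)/2$.
\end{lem}

\begin{proof}
The valuation is centred at the point $o$ given by $x/y=1/y=0$ on the line at infinity $l\subset\PP^2$. Blowing up points over $o$, we get $\pi:S\to\PP^2$ such that the valuation is a multiple of the order along a curve $E\subset S$. Let $\Delta$ be the reduced total transform of $l$ and $\rho$ the number of its components. Put $\Omega=\Omega^1_S(\log\Delta)$. Since $\chi(\Omega^1_S)=-\rho$, the residue sequence gives $\chi(\Omega)=0$.

Contraction with $D$ yields an exact sequence
\[0\to\OO(K_S+\Delta-G)\to\Omega\to\mathcal I_Z(G)\to0,\]
where $Z$ is a finite subscheme and $G$ is a divisor. As $P,Q$ are coprime, $G$ is supported on $\Delta$. At the generic point of $l$ the sheaf $\Omega$ has basis $dx/y,\,dy/y$, so $l$ has coefficient $d-1$ in $G$. At the generic point of $E$ it is generated by forms $dh/h$, so $E$ has negative coefficient in $G$.

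Sections of $G$ or of $G-\Delta$ are thus polynomials with $\deg<0$, and hence zero. Both divisors have $H^2=0$ by Serre duality, since their degrees on a general line exceed $-3$. Using the exact sequence and Serre duality,
\[-h^1(G)=\chi(G)\ge\chi(\mathcal I_Z(G))=-\chi(G-\Delta)=h^1(G-\Delta)\ge0.\]
So $H^1(S,\OO(G))=0$, and therefore $H^1(\PP^2,\pi_*\OO(G))=0$.

Now $\pi_*\OO(G)$ is a subsheaf of $\OO((d-1)l)$ with quotient supported at $o$. By the vanishing just proved, the length of the quotient is at most $h^0(\OO(d-1))=d(d+1)/2$. The stalk of $\OO((d-1)l)$ at $o$ contains $W$, and the elements of the stalk of $\pi_*\OO(G)$ have $\deg<0$. The estimate follows.
\end{proof}

\begin{prop}\label{criterion}
Let $f\in B=k^{[2]}$ be non-constant and let $K=k(f)$. Suppose that $B\otimes_{k[f]}\bar K$ is a domain with normalisation $\bar K[s]$. Then there exist $x,y$ with $B=k[x,y]$ and $f\in k[x,y^p]$.
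\end{prop}

\begin{proof}
Let $\deg$ be the degree in $s$. On the fraction field of $B$, $-\deg$ is a non-trivial valuation which is trivial on $K$, and hence divisorial. Choose coordinates $x,y$ of $B$ with $a=\deg x\le b=\deg y$ and $a+b$ minimal. If $a=0$, then $x$ and $f$ are algebraically dependent and $f\in k[x]$. So let $a>0$, and write $a/b=a'/b'$ in lowest terms.

Let $D=P\partial_x+Q\partial_y$ be $f_y\partial_x-f_x\partial_y$ divided by $\gcd(f_x,f_y)$. It extends to a $\bar K$-derivation of $\bar K(s)$. As $P,Q$ have finitely many common zeros, there are $\alpha,\beta\in B\otimes K$ with
\[1=\alpha P+\beta Q=\Big(\alpha\frac{dx}{ds}+\beta\frac{dy}{ds}\Big)Ds.\]
Thus $\deg Ds\le0$, and so $\deg Dh<\deg h$ for all $h\ne0$.

\medskip

\underline{Step 1}: \textit{If $h\in k(y)[x]$ is monic in $x$, then $\deg h\ge0$.}

Write $c$ for $f$ regarded as an element of $\bar K$. Since $x$ is integral over $\bar K[y]$ and $f(x,y)-c$ is irreducible over $\bar K$, we may scale $f$ to be monic in $x$. The norm of $h$ from $\bar K(s)$ to $\bar K(y)$ is $\pm\prod_\xi(f(\xi,y)-c)$, where $\xi$ runs over the roots of $h$. Up to sign, this is a monic polynomial in $c$ over $k(y)$. As $c$ is transcendental over $k$, its degree in $y$ is non-negative. That degree equals $\deg h$, because $s=\infty$ is the only place over $y=\infty$.

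\medskip

\underline{Step 2}: \textit{$P\in k$ and $Q\in k[x]$.}

We have $\deg P<a$ and $\deg Q<b$. It is therefore enough to show that $\deg P$ and $\deg Q$ are the weighted degrees of $P,Q$ for the weights $(a,b)$. This is clear if the residue $\theta$ of $x^{b'}/y^{a'}$ is transcendental over $k$. Let $\theta\in k$. Then $a'\ge2$, since otherwise $y-\theta^{-1}x^{b'}$ would have smaller degree than $y$. So $b'>a'\ge2$. The numbers $ia$, $0\le i<b'$, are distinct modulo $b$. Hence $\deg$ is the weighted degree on the elements of $k(y)[x]$ of $x$-degree less than $b'$. It remains to show that $d<b'$, in the notation of Lemma \ref{RR}.

For $0\le i\le d$, let $I_i\subseteq y^{d-1-i}k[1/y]$ be the space of coefficients of $x^i$ in the elements of $W^-$ of $x$-degree at most $i$. By Step 1, $I_i\subseteq y^{-1}k[1/y]$. Filtering by $x$-degree, we get
\[\dim W/W^-\ \ge\ \sum_{i=0}^d\dim\big(y^{d-1-i}k[1/y]/I_i\big)\ \ge\ \sum_{i=0}^d(d-i)=\frac{d(d+1)}2.\]
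By Lemma \ref{RR} equality holds, so $y^{-1}\in I_i$ for each $i\le d$. Thus there is a monic $h_i\in k(y)[x]$ of $x$-degree $i$ with $\deg h_i<b$. If $d\ge b'-1$, this gives $(b'-1)a\le\deg h_{b'-1}<b$, that is, $(b'-1)a'<b'$. This is impossible as $a'\ge2$.

\medskip

\underline{Step 3}. If $f_y=0$ we are through. Otherwise $P\ne0$, and we may take $D=\partial_x+Q(x)\partial_y$. Then $D^p=Q^{(p-1)}(x)\partial_y$ kills $f$, so $Q^{(p-1)}=0$ and $Q=R'$ for some $R\in k[x]$. In the coordinates $x,\,y-R$ we have $D=\partial_x$. Hence $f\in k[y-R,x^p]$.
\end{proof}

Proposition A follows from this criterion.

\begin{prop}\label{PropA}
Let $A\subseteq B$ be purely inseparable with $A=k^{[2]}$ and $B=k^{[2]}$. Then there is a chain $B=B_0\supset\dots\supset B_n=A$ such that $B_i=k[x_i,y_i]$ and $B_{i+1}=k[x_i,y_i^p]$ for suitable $x_i,y_i$. Consequently $\mathrm{Aut}_k\,k[x,y]_\perf$ is generated by $\mathrm{Aut}_k\,k[x,y]$ and $(x,y)\mapsto(x,y^p)$.
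\end{prop}

\begin{proof}
Let $A=k[f,g]\ne B$. The extension of fraction fields is non-trivial, as $A$ is normal, so $df\wedge dg=0$ on $B$. By induction on the degree it suffices to find coordinates of $B$ with $A\subseteq k[x,y^p]$. If $df=dg=0$, any coordinates will do. Suppose that $df\ne0$ and let $K=k(f)$. Then $B\otimes_{k[f]}\bar K$ is reduced and purely inseparable over $\bar K[g]$. So it is a domain with normalisation $\bar K[g^{1/p^e}]$ for some $e$. By Proposition \ref{criterion} we may assume $f_y=0$, and then $df\wedge dg=0$ gives $g_y=0$.

For the last assertion, note that an automorphism of $k[x,y]_\perf$ maps $k[x^{p^e},y^{p^e}]$ into $k[x,y]$ when $e$ is large.
\end{proof}

\section{Acyclic plane curves}

In this section $B$, $f$ and $C$ are as in Theorem B, $L$ is the fraction field of $B$, and $K=k(f)$. As in \cite{ZL83}, the plan is to show that the family $f=c$ is isotrivial and to deduce that $f$ is homogeneous for a grading. The first lemma goes back to Ganong \cite{Gan79}; we prove it in the form required.

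\begin{lem}\label{pencil}
There is a smooth projective surface $S\supset\A^2$ on which $f$ extends to a morphism $S\to\PP^1$, with geometrically integral generic fibre, such that:
\begin{enumerate}
\item[\rm(I)] The fibre over $0$ is the closure $\bar C$ of $C$.
\item[\rm(II)] $S\setminus\A^2$ is the union of the fibre over $\infty$ and a curve $E\cong\PP^1$.
\item[\rm(III)] $E\to\PP^1$ is purely inseparable. In particular $q=\bar C\cdot E$ is a power of $p$.
\end{enumerate}
\end{lem}

\begin{proof}
Start with $S_0=\PP^2$ and its line at infinity $E_0$. Let $S_{i+1}$ be the blow-up of $S_i$ at the unique point $o_i$ of $\bar C\setminus C$, with exceptional curve $E_{i+1}$. Let $a_i$ be the order of the pole of $f$ along $E_i$. Once $\bar C$ is smooth and transversal to the boundary, $a_i$ drops by one at each step. So there is a first $s$ with $a_s\le0$. Let $j<s$ be the last index such that $o_j$ lies on no boundary curve other than $E_j$, and put $q=\bar C\cdot E_j$ on $S_j$. The $E_i$ form a basis of the unimodular lattice $\mathrm{Pic}\,S_j$, and $\bar C\sim\sum a_iE_i$ has intersection number $0$ or $q$ with each of them. So $q$ divides $a_0,\dots,a_j$.

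Choose local coordinates $u,v$ at $o_j$ with $E_j=\{v=0\}$. Then $f=\gamma/v^{a_j}$, where $\gamma(u,0)$ has order $q$. If $s>j+1$, the order $\nu$ along $E_s$ is a monomial valuation with $\nu(v)>\nu(u)$. Then $\nu(\gamma)\le q\nu(u)<a_j\nu(v)$, contrary to $a_s\le0$. Hence $s=j+1$ and $a_s=a_j-\mathrm{mult}_{o_j}\bar C$. Since $\mathrm{mult}_{o_j}\bar C\le q\le a_j$, these three numbers are equal. On $S=S_s$ the zeros and poles of $f$ are therefore disjoint, and (I) and (II) hold with $E=E_s$. The generic fibre is geometrically integral because the fibre over $0$ is.

The function $f|_E$ has one zero and one pole, both of order $q$. Suppose that a prime $r\ne p$ divides $q$. The normalisation of $S$ in $L(f^{1/r})$ is \'etale over $S\setminus\bar C$. The fibre over $\infty$ is a tree of smooth rational curves, so its inverse image has $r$ connected components. But this is a fibre of the proper morphism $f^{1/r}$, whose generic fibre is geometrically connected. This contradiction proves (III).
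\end{proof}

\begin{lem}\label{Kummer}
Let $n$ be prime to $p$ and let $\nu$ be a divisorial valuation of $L(f^{1/n})$ with $\nu(f)>0$. If the residue field of $\nu$ is not rational, then the centre of $\nu$ on $S$ is a singular point of the affine curve $C$.
\end{lem}

\begin{proof}
The centre lies in $\bar C$. It is not $\bar C$ itself, along which the extension is totally ramified. So it is a point $o$. Blow up successive centres until $\nu|_L$ is given by the last exceptional curve $\Gamma\cong\PP^1$. Let $m$ be the order of $f$ along $\Gamma$, and let $\gamma\in L$ have order one along $\Gamma$. The residue field of $\nu$ is obtained from $k(\Gamma)$ by taking a root of order $\gcd(n,m)$ of $(f/\gamma^m)|_\Gamma$. This tame cover is branched only where $\Gamma$ meets other components of $\dv f$. Being non-rational, it has at least three branch points. So $o$ is not a smooth point of $C$.

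Suppose that $o\in E$. Then $\Gamma$ must meet two other components of the total transform of $E$, and must meet the strict transform of $\bar C$ at a third point. Let $e$ be the multiplicity of $\Gamma$ in the pull-back of $E$. The projection formula gives $q=e\,(\bar C\cdot\Gamma)$, so $e$ is a power of $p$.

The total transform of $E$ is a tree. Hence one of its two branches at $\Gamma$ consists of exceptional curves which meet the strict transform of neither $E$ nor $\bar C$. The pull-backs of $E$ and of $\bar C$ have degree zero on each curve of this branch. By negative definiteness, their multiplicities on the branch are determined linearly by their multiplicities along $\Gamma$. So if $e',m'$ are their multiplicities along the curve $\Gamma'$ of the branch which meets $\Gamma$, then $m'/m=e'/e$. It follows that $\gcd(n,m)$ divides $m'$, and $\Gamma\cap\Gamma'$ is not a branch point. This is a contradiction.
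\end{proof}

Next comes an $\ell$-adic form of Suzuki's count of Euler characteristics \cite{Suz74}.

\begin{lem}\label{tame}
Every $f-c$, $c\in k$, is irreducible. The sheaf $\mathcal H=R^1f_!\Q_\ell$ of $f:\A^2\to\A^1$ is lisse on $\A^1\setminus\{0\}$ and tame at $0$ and $\infty$.
\end{lem}

\begin{proof}
Since $R^0f_!\Q_\ell=0$, we have $H^0_c(\A^1,\mathcal H)=H^1_c(\A^2,\Q_\ell)=0$. So the stalk of $\mathcal H$ at $c$, of dimension $r_c$, injects into the generic stalk, of dimension $r$. Let $n_c$ be the number of components of $V(f-c)$. The sheaf $R^2f_!\Q_\ell$ is generically constant of rank one and has stalks of dimension $n_c$. The equality $\chi_c(\A^2)=1$ and the Grothendieck--Ogg--Shafarevich formula \cite{Ray65} give
\[\sum_{c\in k}(n_c-1)=\chi_c(\A^1,\mathcal H)=r-\sum_{c\in k}(r-r_c+\mathrm{Sw}_c)-\mathrm{Sw}_\infty,\]
where Sw denotes the Swan conductor. Our hypothesis on $C$ gives $r_0=0$. Hence all $n_c=1$, all Swan conductors vanish, and $r_c=r$ for $c\ne0$. Finally, $f-c$ is not a proper power because $f$ is irreducible.
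\end{proof}

Let $g$ be the genus of the normalisation of the geometric generic fibre.

\begin{lem}\label{isotrivial}
If $g=0$, then $f$ is a $p$-variable. If $g>0$, there are an integer $n$ prime to $p$ and a smooth affine curve $\Gamma$ of genus $g$ over $k$ such that, with $z=f^{1/n}$,
\[B[z^{\pm1}]_\perf=\OO(\Gamma)[z^{\pm1}]_\perf\]
and $\OO(\Gamma)$ is stable under the Galois group of $L(z)/L$.
\end{lem}

\begin{proof}
Choose $K_1=K^{1/p^e}$ such that $LK_1$ is the function field of a smooth projective curve $\mathcal C$ over $K_1$ whose point at infinity is rational. This is possible by Lemma \ref{pencil} (III).

Let $g=0$. Then $LK_1=K_1(s)$, where $s$ has its pole at infinity, and $KL^{p^e}=K(s^{p^e})$. The ring $A=B\cap KL^{p^e}$ lies between $B^{p^e}$ and $B$, so it is of finite type over $k[f]$. Its generic fibre is $K[s^{p^e}]$, and $A/(f-c)A\subseteq B/(f-c)B$ is a domain. By Theorem \ref{Dutta}, $A=k[f]^{[1]}$.

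Now let $g>0$. The generic fibre of $S$ is regular, hence geometrically unibranch. Every fibre has one point at infinity. So the generic stalk of $\mathcal H$ is $H^1(\mathcal C_{\bar K},\Q_\ell)$ and its stalk at $c$ is $H^1(S_c,\Q_\ell)$.

We claim that $\mathcal C$ has good reduction at each $c\in k^*$. Its Jacobian does, by Lemma \ref{tame}, so $\mathcal C$ has semistable reduction \cite{DM69}. After a finite base change, take a semistable model which dominates $S$. Its special fibre is a tree of smooth curves $N_i$ whose genera add up to $g$. The specialisation map of $\mathcal H$ is bijective and factors through $\bigoplus H^1(N_i)$. Each $N_i\to S_c$ lifts to the normalisation of the irreducible curve $S_c$. Hence this normalisation has genus at least $g$. Some $N_i$ dominates it and so has genus $g$, which proves the claim.

The monodromy of $\mathcal H$ on $\A^1\setminus\{0\}$ is tame, hence procyclic, and it is quasi-unipotent. Choose $n$ prime to $p$ such that it becomes unipotent over $K_1(z)$. Over this field $\mathcal C$ is semistable at $0,\infty$ and smooth elsewhere. By a theorem of Szpiro (\cite{Szp79}, 3.3), valid in all characteristics, a semistable family of curves of genus at least $2$ over $\PP^1$ with at most two singular fibres is isotrivial. For $g=1$, unipotent procyclic monodromy gives infinitely many rational torsion points, and isotriviality follows from the Lang--N\'eron theorem.

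Thus $\mathcal C$ is a twist of a curve $\bar\Gamma$ over $k$ by its finite group of automorphisms (fixing the origin if $g=1$). This group acts faithfully on $H^1$. Over $K_1(z)$ the monodromy is both finite and unipotent, so the twist is trivial: $LK_1(z)=k(\bar\Gamma)(z^{1/p^e})$. As $g>0$, the point at infinity is a $k$-point of $\bar\Gamma$; let $\Gamma$ be its complement. The automorphisms of the pointed curve $\bar\Gamma$ are defined over $k$, so the Galois group preserves $\OO(\Gamma)$.

It remains to identify the normalisation of $B[z^{\pm1/p^e}]$ with $\OO(\Gamma)[z^{\pm1/p^e}]$. These rings have the same generic fibre. Over $z=z_0\in k^*$ each has exactly one prime divisor, and that divisor has genus $g$. The two divisors coincide, since a divisorial valuation centred at a point of $\bar\Gamma\times\A^1$ has rational residue field. Both rings are normal, so they are equal.
\end{proof}

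We can now classify the curves $C$.

\begin{thm}\label{ThB}
There exist $X,Y$ with $B_\perf=k[X,Y]_\perf$ such that either $f=X$, or $C$ is singular and $f=X^a-Y^b$ with $a,b\ge2$ prime to each other and to $p$.
\end{thm}

\begin{proof}
By Lemma \ref{isotrivial} we may assume $g>0$. The powers of $z$ then grade $B[1/f]_\perf$ by $\Z[1/p]$. The element $f$ is homogeneous of degree $n$, and there are non-constant elements of degree $0$. Let $\Lambda$ be the field of homogeneous fractions of degree $0$; it has transcendence degree one. Let $\nu$ be the valuation given by the lowest degree. It is induced by the order along $\bar\Gamma\times\{0\}$, so by Lemma \ref{Kummer} it is centred at a singular point $o$ of $C$. Thus $\nu\ge0$ on $B_\perf$, and $\nu(h)>0$ exactly when $h(o)=0$. In particular $\Lambda\cap B_\perf=k$.

\medskip

\underline{Step 1}: \textit{$B_\perf$ is a graded subring of $B[1/f]_\perf$.}

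Let $v$ be the $f$-adic valuation, so that $B_\perf$ is defined by $v\ge0$. A non-constant $h\in B[1/f]_\perf$ of degree $0$ has $v(h)<0$. Therefore $v|_\Lambda$ has residue field $k$. The element $\xi=hf^{-v(h)}\in B_\perf$ is homogeneous of positive degree. It vanishes at $o$, but not identically on $C$.

Let $h_i,h_j$ be homogeneous of degrees $i,j$ with $v(h_i)=v(h_j)$. Then $(h_i/h_j)^{\deg\xi}/\xi^{i-j}$ lies in $\Lambda$ and has value $0$, so it is a non-zero constant on $C$. Hence the order of $(h_i/h_j)|_C$ at the place over $o$ is a fixed positive multiple of $i-j$. So no cancellation can occur between components of different degrees: $v(\sum h_i)=\min v(h_i)$. This proves Step 1.

\medskip

\underline{Step 2}: \textit{The homogeneous primes.}

Blow up points over $o$ until $\nu|_L$ is given by the last exceptional curve $E'\cong\PP^1$. The residue field of $\nu$ on $L_\perf$ is $\Lambda$, so $\Lambda=k(E')_\perf$. Every homogeneous element of $B_\perf$ is a constant times a product of fractional powers of homogeneous prime elements $U$ of $B$. We take these primes up to constants. There are at least two of them, as $\Lambda\neq k$. The functions $U^{\deg U'}/U'^{\deg U}$ show that their valuations $v_U$ restrict to non-trivial, pairwise distinct places of $\Lambda$.

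Let $h\in k(E')$ have divisor $P-P'$. Being non-constant of degree $0$, it has a non-trivial numerator and denominator in $B_\perf$. So each point $P$ of $E'$ comes from exactly one prime $U$. Put $T_P=U^{v_U(h)}$, which does not depend on $P'$. Write $T_P=U_P^{a_P}$, where $a_P$ is a positive integer prime to $p$ and $U_P=U^{p^j}$ with $j\in\Z$. Since $T_P/T_{P'}$ has divisor $P-P'$, all the $T_P$ lie in one two-dimensional $k$-vector space, and any two of them span it.

\medskip

\underline{Step 3}: \textit{$a_P=1$ with at most two exceptions.}

Suppose that $P$ lies on no other exceptional curve; this excludes at most two points. For $h\in B$, divide $h$ by the largest possible power of a local equation of $E'$, restrict to $E'$, and let $\omega(h)$ be the order at $P$. Then $\omega$ extends to a homomorphism $L_\perf^*\to\Z[1/p]$ which is non-negative on $B_\perf$. It depends only on the lowest homogeneous component, and on $\Lambda$ it is the order at $P$. Hence $\omega(T_P)=\omega(T_{P'})+1$ for all $P'\ne P$.

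A general linear polynomial vanishing at $o$ has $\omega=0$, and its lowest component has positive degree. So $\omega(T_{P'})=0$ for some $P'$, necessarily different from $P$. Thus $a_P\,\omega(U_P)=1$, and $a_P=1$.

\medskip

Choose $P_1\neq P_2$ such that $a_P=1$ for all other $P$, and put $X=U_{P_1}$, $Y=U_{P_2}$, $a=a_{P_1}$, $b=a_{P_2}$. Every other $U_P$ is a linear combination of $X^a$ and $Y^b$. Hence $B_\perf=k[X,Y]_\perf$. Such a combination has only one prime factor, so $a$ and $b$ are coprime. Finally, $f$ is a homogeneous prime. After scaling or interchanging $X,Y$ and replacing them by $X^{p^j},Y^{p^j}$, it is $X$ or $X^a-Y^b$. As $g>0$, it is the latter, with $a,b\ge2$.
\end{proof}

\section{Generic $\mathbb A^2$-fibrations over the affine line}

An \textit{exponential map} $\phi:B\to B[U]$ on a $k$-domain $B$ is the coaction of a $\mathbb G_a$-action. Its ring of invariants is factorially closed. The \textit{Derksen invariant} $\mathrm{DK}(B)$ is the subalgebra generated by the invariants of all non-trivial exponential maps. Clearly $\mathrm{DK}(k^{[3]})=k^{[3]}$. We shall need the following result of Gupta (\cite{Gup14b}, 3.3 and 3.7).

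\begin{thm}\label{Gupta}
Let $A=k[\zeta,Y,x,y]/(\zeta^mY-f(x,y))$, where $m\ge2$ and $f\ne0$. Then $k[\zeta,x,y]\subseteq\mathrm{DK}(A)$. If $\mathrm{DK}(A)=A$, then $f=a_0(x_1)+a_1(x_1)y_1$ for some coordinates $x_1,y_1$ of $k[x,y]$.
\end{thm}

Let $B$ be a regular affine $k$-domain and $t\in B$ an element such that
\begin{enumerate}
\item[\rm(1)] $B\otimes_{k[t]}k(t)=k(t)^{[2]}$.
\item[\rm(2)] For each $c\in k$, the fibre $V_c=\Spec B/(t-c)B$ is integral and $H^3_c(V_c,\Q_\ell)=0$.
\end{enumerate}
As in \cite{Kal02}, we view $B$ as a modification of a polynomial subring. Choose $x,y\in B$ which generate $B\otimes k(t)$ over $k(t)$. If the prime ideal $(t-c)B\cap k[x,y]$ contains a variable, we change coordinates so that this variable is $y$, and replace $y$ by $y/(t-c)$. This divides the regular form $dt\wedge dx\wedge dy$ by $t-c$, so it can happen only finitely often. Thus we may assume:
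\begin{enumerate}
\item[$(*)$] For each $c\in k$, the ideal $(t-c)B\cap k[x,y]$ is either zero or generated by an irreducible polynomial $f_c$ which is not a variable.
\end{enumerate}
In the first case $B$ and $k[t,x,y]$ agree over $k[t]_{(t-c)}$; compare (\cite{DD}, 2.1). The second case occurs for only finitely many $c$.

\medskip

In the next three lemmas we use only (1), (2) and the assumption that $tB\cap k[x,y]=(f)$ with $f$ irreducible. Put $R=k[t]_{(t)}$, $V=V_0$ and $C=V(f)\subset\A^2$. Let $\Gamma$ be the normalisation of $C$ in the algebraic closure of $k(C)$ in $k(V)$.

\begin{lem}\label{count}
We have $\Gamma\cong\A^1$, so the normalisation of $C$ is $\A^1$. If $\Gamma$ has $r$ points over a point $o\in C$, then the fibre of $V\to C$ over $o$ contains at least $r$ curves.
\end{lem}

\begin{proof}
Let $\Sigma\subset C$ be finite, with inverse image $V_\Sigma$ in $V$. Let $\Gamma'\subseteq\Gamma$ be the inverse image of $C\setminus\Sigma$, and let $V'$ be the smooth locus of the normalisation of $V\setminus V_\Sigma$. By (2), $H^2_c(V_\Sigma)$ maps onto $H^3_c(V\setminus V_\Sigma)$. The latter maps onto $H^3_c$ of the normalisation, because normalisation is an isomorphism off a curve. Removing finitely many points does not change $H^3_c$, and $H^3_c(V')$ is dual to $H^1(V')$. Since $V'$ dominates $\Gamma'$, the space $H^1(V')$ contains $H^1(\Gamma')$. So the number of curves in $V_\Sigma$ is at least $\dim H^1(\Gamma')$. Now take $\Sigma=\emptyset$ and $\Sigma=\{o\}$.
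\end{proof}

For $n\ge0$ let $J_n\subseteq k[x,y]$ be the image of $t^nB\cap k[t,x,y]$ modulo $t$. Note that $f^n\in J_n\subseteq(f)$ for $n\ge1$. The key point is that these ideals are asymptotically principal.

\begin{lem}\label{principal}
There is a rational number $\mu\ge1$ such that $J_n\subseteq(f^{\lceil n/\mu\rceil})$ for all $n$, with equality for all sufficiently divisible $n$.
\end{lem}

\begin{proof}
Write $B\otimes R=R[x,y][I/t^N]$, where the ideal $I$ contains $t^N$ and is not contained in $(t)$. Let $\pi:\bar X\to\Spec R[x,y]$ be the normalised blow-up of $I$, and write $I\OO_{\bar X}=\OO(-\Theta)$. The support of $\Theta$ consists of all the exceptional divisors, and $-\Theta$ is $\pi$-ample. The Cartier divisor $H=\dv t^N-\Theta$ is effective and $\pi$-ample, and its complement is $X=\Spec(B\otimes R)$. Its only non-exceptional component is the strict transform $H_0$ of the plane $t=0$, with coefficient $N$. The only exceptional divisor not in $H$ is the closure of $V$.

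Fix $o\in C$. Let $O$ be the henselisation of $R[x,y]$ at the point $o$ of the plane $t=0$, and put $\bar O=O/tO$. We make the base change to $O$ and keep the notation. The generic fibre of $V$ over $\Gamma$ is geometrically irreducible. So the closure of $V$ breaks up into components $E_1,\dots,E_r$, one for each point of $\Gamma$ over $o$. We use the following form of the negativity lemma.

\medskip

(N) \textit{Let $\Delta$ be a $\Q$-Cartier divisor whose negative coefficients occur only at exceptional components of $H$. If $\Delta\cdot\gamma\le0$ for every curve $\gamma$ which lies in $H$ and in a fibre of $\pi$, then $\Delta\ge0$.}

\medskip

If not, let $\lambda>0$ be least with $\Delta+\lambda\Theta\ge0$. Some exceptional component of $H$ has coefficient zero in this divisor. It contains a curve $\gamma$ in a fibre of $\pi$ which is not in the support. Then $0\le(\Delta+\lambda\Theta)\cdot\gamma<0$, which is absurd.

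\medskip

By Lemma \ref{count} there are $r$ distinct curves in $V$ over $o$. Let $L_1,\dots,L_r$ be their closures in $\bar X$. Take a general point $P_i\in L_i$ and a function near $P_i$ which restricts to a uniformising parameter of $L_i$. Its zero scheme is quasi-finite over $O$ at $P_i$. As $O$ is henselian, it has a connected component $Z_i$ through $P_i$ which is finite over $O$. Thus $Z_i$ is an effective Cartier divisor on $\bar X$, disjoint from $H$, with no exceptional component, and $Z_i\cdot L_j=\delta_{ij}$. Since $O$ is factorial, there is $G_i\in O$ with
\[\dv G_i=Z_i+\sum_ja_{ij}E_j+T_i\]
on $\bar X$, where $T_i$ is supported on the exceptional components of $H$.

The matrix $(a_{ij})$ is invertible. Indeed, suppose that $\sum_ic_ia_{ij}=0$ for all $j$. Then $\sum c_iT_i\sim_\Q-\sum c_iZ_i$ has degree zero on the curves in $H$. By (N), applied to this divisor and to its negative, it is zero. Intersecting with $L_i$ gives $c_i=0$.

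So we can choose $c_i\in\Q$ with $\sum_ic_ia_{ij}=1$ for all $j$. Each $E_j$ has coefficient one in $\dv t$. Therefore
\[H'=\dv t-\sum c_i(\dv G_i-Z_i)\ \sim_\Q\ \sum c_iZ_i\]
is supported on $H$ and has coefficient one at $H_0$. By (N), $H'-H/N\ge0$. Since $L_i$ is not contained in $H$, we get
\[c_i=H'\cdot L_i\ge H\cdot L_i/N>0.\]
Choose $M\geq 1$ with all $Mc_i$ integral, and put $G=\prod G_i^{Mc_i}\in O$. Then $G/t^M$ is regular on $X$. By flatness of $O$, the image $\bar G$ of $G$ in $\bar O$ lies in $J_M\bar O$.

Now let $h\in t^nB\cap k[t,x,y]$, with image $\bar h\in J_n$. By (N), $\dv(h/t^n)+nH'\ge0$. Hence $h^M/G^n$ is regular off $\bigcup Z_i$, and in particular along $H_0$. As $H_0\to\Spec\bar O$ is proper and birational, we obtain
\begin{equation}\label{eq}
\bar h^M\in\bar G^{\,n}\bar O\qquad\text{for all }\bar h\in J_n.
\end{equation}
Since $\bar O$ is normal, it follows that $J_{Me}\bar O=\bar G^{\,e}\bar O$ for all $e\geq 1$. Thus $J_M$ is principal at $o$. As $f^M\in J_M\subseteq(f)$, it is generated there by $f^{M'}$ with $1\le M'\le M$.

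Put $\mu=M/M'$. Then (\ref{eq}) gives the asserted inclusion. The order of $J_n$ along $C$ is $n/\mu$ for sufficiently divisible $n$, so $\mu$ does not depend on $o$. The open sets on which $J_n=(f^{n/\mu})$ cover $\A^2$ and grow when $n$ is replaced by a multiple. Hence one of them is $\A^2$.
\end{proof}

\begin{lem}\label{slope}
If $\mathrm{DK}(B)=B$ and $f$ is not a variable, then $\mu=1$ and $B\otimes R=R[x,y,f/t]$.
\end{lem}

\begin{proof}
Let $w$ be the $t$-adic valuation of the polynomial ring $k[t,x,y]$, extended to its fraction field. The graded ring of $B$ with respect to $w$ is
\[\mathcal G=k[t,x,y]\oplus\bigoplus_{n>0}J_nt^{-n}.\]
By Lemma \ref{principal}, its normalisation $\mathcal G'$ is obtained on replacing $J_n$ by $(f^{\lceil n/\mu\rceil})$. Since $w(f/t)<0$ and $\mathrm{DK}(B)=B$, some non-trivial exponential map $\phi=\sum D_iU^i$ has an invariant $\xi$ with $w(\xi)<0$.

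We homogenise $\phi$ as in \cite{DHM01}. Give $U$ the least value $w(U)\in\Q$ for which $w(D_i(h)U^i)\ge w(h)$ for all $i\ge1$ and $h\in\{t,x,y\}$. Then $w(\phi(h))=w(h)$ for all $h\in k[t,x,y]$, and hence for all $h\in B$. So $\phi$ induces an exponential map of $\mathcal G$ which fixes the leading form of $\xi$. It is non-trivial by the choice of $w(U)$, and it extends to $\mathcal G'$.

Write $\mu=m/m'$ in lowest terms. The element $\eta=f^{m'}t^{-m}$ divides a power of the leading form of $\xi$ in $\mathcal G'$, so it is invariant. Choose $i,j\ge0$ with $mi-m'j=1$ and put $\zeta_0=f^it^{-j}$. The monomials $\eta,\zeta_0$ generate the same group as $f,t$, and
\[\mathcal G'[1/\eta]=k[\eta^{\pm1},\zeta_0,x,y]/(\zeta_0^m-\eta^jf).\]
Suppose that $m\ge2$. Choose $e\ge1$ with $m\mid ej+1$, adjoin an invariant $Y$ with $Y^e=\eta$, and put $\zeta=\zeta_0Y^{-(ej+1)/m}$. The resulting ring is $A[1/Y]$, with $A$ as in Theorem \ref{Gupta}. After multiplying $U$ by a power of $Y$, we get a non-trivial exponential map of $A$ which fixes $Y$. Hence $\mathrm{DK}(A)=A$ and $f=a_0(x_1)+a_1(x_1)y_1$. Now $f$ is irreducible, and $C$ has no non-constant units by Lemma \ref{count}. So $a_1$ is constant and $f$ is a variable, a contradiction. Thus $m=1$, and $\mu=1$.

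Put $z=f/t$ and $B_1=R[x,y,z]$, so that $B_1/tB_1=\OO(C)[z]$. Suppose that $h=\sum_{i\le d}h_i(x,y)z^i$ lies in $tB$, with $h_d\notin(f)$. Then $t^dh$ shows that $h_df^d\in J_{d+1}\subseteq(f^{d+1})$, which is false. So $B_1/tB_1\to B/tB$ is injective. As $B_1$ and $B\otimes R$ agree after inverting $t$, they are equal.
\end{proof}

These lemmas yield a structure theorem.

\begin{thm}\label{structure}
Let $B$ be a regular affine $k$-domain and $t\in B$. Suppose that {\rm(1)} and {\rm(2)} hold and that $\mathrm{DK}(B)=B$. Then
\[B=k[t,x,y,z]/(a(t)z-f(t,x,y)),\]
where $a$ is square-free and $f(c,x,y)$ is a line but not a variable for each root $c$ of $a$. Moreover:
\begin{enumerate}
\item[\rm(I)] $B$ is an $\A^2$-fibration over $k[t]$.
\item[\rm(II)] $B^{[1]}=k[t]^{[3]}$.
\item[\rm(III)] $B$ is purely inseparable over $k[t,G,H]$ for some $G,H\in B$.
\end{enumerate}
\end{thm}

\begin{proof}
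Choose $x,y$ as in $(*)$. Let $a=\prod(t-c)$, taken over the $c$ for which $f_c$ is defined, and choose $f$ with $f(c,x,y)=f_c$ for these $c$. By Lemma \ref{slope}, $B=k[t,x,y,f/a]$ locally over $k[t]$, and hence globally. Near $t=c$ the threefold has the equation $(t-c)z'=f_c(x,y)$. Since $B$ is regular, the curve $f_c=0$ is smooth. By Lemma \ref{count}, $f_c$ is a line.

\medskip

(I): The fibre over a root $c$ of $a$ is $(k[x,y]/(f_c))^{[1]}=k^{[2]}$. The other fibres are clearly planes.

\medskip

(II): We use the argument of Asanuma \cite{Asa87}. By interpolation there is $\tau\in k[t,x,y]$ such that $k[t,x,y]/(a,f)$ is the polynomial ring in $\tau$ over $k[t]/(a)$. Choose $\alpha,\beta\in k[t,T]$ with $x\equiv\alpha(t,\tau)$ and $y\equiv\beta(t,\tau)$ modulo $(a,f)$. Then $f(t,\alpha,\beta)\equiv0$ and $\tau(t,\alpha,\beta)\equiv T$ modulo $a$. Since $f\in aB$, the elements
\[W_1=aW+\tau,\qquad x_1=\frac{x-\alpha(t,W_1)}a,\qquad y_1=\frac{y-\beta(t,W_1)}a\]
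lie in $B[W]=B^{[1]}$. The ring $A=k[t,W_1,x_1,y_1]$ contains $x$ and $y$. The two congruences show that $f$ and $W_1-\tau$ lie in $aA$. So $A$ contains $z$ and $W$, and $B[W]=A=k[t]^{[3]}$.

\medskip

(III): By Theorem \ref{ThB}, each $f_c$ is a $p$-variable. Call the maps $(x+P(y),y)$ and $(x,y+P(x))$, with $P\in k[T]_\perf$, \textit{elementary}. The maps $(\lambda x^{p^i},\lambda'y^{p^j})$ normalise the set of elementary maps. By Proposition \ref{PropA} and van der Kulk's theorem \cite{vdK53}, the two kinds together generate $\mathrm{Aut}_k\,k[x,y]_\perf$. So there is a product $\sigma_c$ of elementary maps whose second component is $\lambda_cf_c^{\epsilon_c}$, where $\lambda_c\in k^*$ and $\epsilon_c\in p^{\Z}$.

Let $e_c\in k[t]$ be $1$ at $c$ and $0$ at the other roots of $a$. In each elementary factor of $\sigma_c$ replace $P$ by $e_c^{p^N}P$, and compose the resulting maps over all $c$. This gives $X,Y$ with $k[t,X,Y]_\perf=k[t,x,y]_\perf$. For large $N$, each $Y-\lambda_cf_c^{\epsilon_c}$ is divisible by $(t-c)^{\epsilon_c}$ in this ring. Checking locally over $k[t]$, we find
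\[B_\perf=k\big[t,\ X,\ Y/\textstyle\prod_c(t-c)^{\epsilon_c}\big]_\perf.\]
Suitable $p$-power powers of the last two generators serve as $G$ and $H$.
\end{proof}

Theorem A is the case $B=k^{[3]}$.

\begin{thm}\label{ThA}
Let $F\in B=k^{[3]}$ be such that $B\otimes_{k[F]}k(F)=k(F)^{[2]}$. Then all the conclusions of Theorem \ref{structure} hold with $t=F$.
\end{thm}

\begin{proof}
Only (2) has to be checked. A factor of $F-c$ is a unit of $B\otimes k(F)$, so it lies in $k(F)\cap B=k[F]$. Hence $F-c$ is prime. Choose a finite set $\Sigma\subset k$ containing $c$ such that the complement $U$ of $F^{-1}(\Sigma)$ is $(\A^1\setminus\Sigma)\times\A^2$. In the exact sequence
\[H^3_c(\A^3)\to H^3_c(F^{-1}(\Sigma))\to H^4_c(U)\]
both outer terms vanish. So $H^3_c(V_c)=0$.
\end{proof}

\begin{cor}\label{cancel}
Let $A$ be an $\A^2$-fibration over $k[t]$ with $A\ne k[t]^{[2]}$. Then there is $c\in k$ such that, for every $n\ge2$, the ring $B=A[s]/(s^n-t+c)$ is stably polynomial over $k$ but $B\ne k^{[3]}$.
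\end{cor}

\begin{proof}
The ring $A$ is regular and satisfies (1) and (2). Choose $x,y\in A$ as in $(*)$. Since $A\ne k[t,x,y]$, some $f_c$ is defined. Now $B$ is an $\A^2$-fibration over $k[s]$. It is stably polynomial by Asanuma's structure theorem (\cite{Asa87}, 3.4) and the Quillen--Suslin theorem. We have $sB\cap k[x,y]=(f_c)$ and $f_c\in s^nB$, so $\mu\ge n$ for the pair $(B,s)$. By Lemma \ref{slope}, $\mathrm{DK}(B)\ne B$.
\end{proof}

\begin{rem}\label{last}
In Theorem \ref{ThA}, $F$ is a variable unless one of the threefolds of Theorem \ref{structure} with $a$ non-constant is a polynomial ring. We leave this open. The first case is $tz=f(x,y)$, where $f$ is a line which is not a variable. In four variables over $\mathbb C$, a polynomial which is not a variable but becomes one after adjoining an indeterminate is given in \cite{Ope26}.

\medskip

None of the following three hypotheses can be removed from Theorem \ref{structure}. The threefold $tz=x^2+y^3$ lacks only regularity. The threefold $tz=xy-1$ lacks only the vanishing of $H^3_c$. The Russell cubic $t^2z+t+x^2+y^3=0$ lacks only the condition on $\mathrm{DK}$. In each case the fibre $t=0$ is not a plane.

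\medskip

Finally, let $f=x+x^{rp}+y^{p^2}$, with $r>1$ prime to $p$. This is the line of Segre and Nagata, and it is not a variable. So the passage to $B_\perf$ in Theorem B cannot be avoided. As an element of $k[x,y,z]$, $f$ has planes for all its closed fibres. It does not satisfy (II) of Theorem A, for otherwise its generic fibre in $k[x,y]$ would be $\A^1$ by cancellation for the line, contrary to Theorem \ref{Dutta}. Thus the generic fibre in Theorem A cannot be replaced by the closed fibres.
\end{rem}

\end{document}
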